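\documentclass[11pt]{amsart}
\usepackage{amsmath, amssymb, slashed, enumerate, hyperref}
\usepackage[text={6in,8.5in},centering,letterpaper]{geometry}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{definition}[theorem]{Definition}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}

\def\Z{\mathbb{Z}}
\def\R{\mathbb{R}}
\def\C{\mathbb{C}}
\def\HH{\mathbb{H}}
\def\Spin{\mathbb{S}}
\def\B{\mathcal{B}}
\def\D{\mathcal{D}}
\def\s{\mathfrak{s}}
\def\tf{\mathfrak{t}}
\def\dirac{\slashed{\partial}}
\def\Dirac{\slashed{D}}
\def\pin{\operatorname{Pin}(2)}
\def\ind{\operatorname{ind}}
\def\pr{\operatorname{pr}}

\begin{document}

\title[Dirac operators and the Triangulation Conjecture]{Dirac operators, a cohomological index, and the Triangulation Conjecture}
\author{Claude}
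\date{Autonomous unpublished manuscript}

\begin{abstract}
Manolescu disproved the Triangulation Conjecture by constructing an invariant of spin rational homology $3$-spheres that lifts the Rokhlin invariant, changes sign with the orientation, and is monotone under negative-definite spin cobordisms. We give a short proof that such an invariant exists. Ours is the normalized cohomological index of an explicit open set in a finite-dimensional sphere of spinors. The proof uses no Floer homology, Conley index or moduli space. All the differential equations solved in it are linear.
\end{abstract}

\maketitle

\section{Introduction}

The Triangulation Conjecture asserted that every topological manifold is homeomorphic to a simplicial complex. It holds up to dimension three, and the work of Freedman and Casson gives counterexamples in dimension four \cite{AM}. In higher dimensions, Galewski and Stern \cite{GS} and Matumoto \cite{Matumoto} turned it into a question about homology $3$-spheres, which Manolescu answered in \cite{Man}.

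The question concerns the Rokhlin invariant. Any closed spin $3$-manifold $(Y,\s)$ bounds a compact, smooth, spin $4$-manifold $W$. The Rokhlin invariant $\mu(Y,\s)$ is the class of $\sigma(W)/8$ modulo $2\Z$, where $\sigma$ is the signature. We give a new proof of the main theorem of \cite{Man}:

\begin{theorem}[Manolescu]
\label{thm:main}
There is an invariant $\beta(Y,\s)\in\frac18\Z$ of oriented rational homology $3$-spheres $Y$ with spin structure $\s$ such that:
\begin{enumerate}
\item $\beta(-Y,\s)=-\beta(Y,\s)$;
\item $-\beta(Y,\s)\equiv\mu(Y,\s) \pmod{2\Z}$;
\item for every smooth, negative-definite, spin cobordism $(W,\tf)$ from $Y_0$ to $Y_1$,
$$\beta(Y_1,\tf|_{Y_1})\geq\beta(Y_0,\tf|_{Y_0})+\tfrac18 b_2(W).$$
\end{enumerate}
\end{theorem}

If an integral homology sphere $Y$ is homology cobordant to $-Y$, then (3) gives $\beta(Y)=\beta(-Y)$. Hence $\beta(Y)=0$ by (1), and $\mu(Y)=0$ by (2). With \cite{GS5, GS, Matumoto}, this yields:

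\begin{corollary}[Manolescu]
No integral homology $3$-sphere of Rokhlin invariant one has order two in the homology cobordism group. Consequently, non-triangulable closed manifolds exist in each dimension $n\geq5$.
\end{corollary}

We know of two earlier proofs of Theorem~\ref{thm:main}, and both build a $\pin$-equivariant Seiberg-Witten Floer homology. Manolescu's proof rests on \cite{Spectrum, Khandhawit}. It needs compactness theorems for exact and approximate Seiberg-Witten trajectories, the equivariant Conley index and its duality theory, relative Bauer-Furuta invariants, and Borel and Tate homology. Lin's proof \cite{Lin} extends the compactness, transversality and gluing theory of \cite{KM} to the Morse-Bott setting. The proof below needs none of these. Besides the Sobolev embedding and trace theorems, its analytic inputs are three classical linear facts, stated in Section~\ref{sec:dirac}. Its topological inputs are Poincar\'e duality and a cup product in an $\mathbb{RP}^2$-bundle over $\mathbb{HP}^{n-1}$.

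The idea is easiest to see on a closed, spin, negative-definite $4$-manifold. Let $\Dirac_a$ be the Dirac operator twisted by a real one-form $a$. The Weitzenb\"ock formula for $\|\Dirac_a\Phi\|^2$ contains a term linear in $d^+a$, and since $b_2^+=0$ we may prescribe $d^+a$ freely. Instead of solving equations for the pair $(a,\Phi)$, we write down a bounded function $a(\Phi)$ such that $\|\Dirac_{a(\Phi)}\Phi\|\geq1$ for all spinors of unit $L^2$ norm. A Borsuk-Ulam argument then shows that $\ind\Dirac\leq0$, which means that $b_2=0$.

If there is a boundary $Y$, the formula has the extra term $\langle\dirac_b\phi,\phi\rangle$, where $b=a|_Y$ and $\phi=\Phi|_Y$. Take $b$ coclosed, and split it as $b^-+b^+$ according to the sign of the operator $*d$. We are free to prescribe $b^-$, and if the collar of $Y$ is long, then this choice has little effect on $b^+$. This suggests the function
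$$f_r(\phi)=\max_{\|b^-\|\leq r}\ \min_{\|b^+\|\leq r}\ \langle\dirac_{b^-+b^+}\phi,\phi\rangle,$$
where the balls are taken in a Sobolev norm. We define $\beta_r(Y)$ as a normalized cohomological index of the set $\{f_r<0\}$ in a finite-dimensional sphere of spinors. Reversing the orientation replaces $f_r$ by $-f_r$. The sets $\{f_r<0\}$ and $\{f_r>0\}$ are disjoint, and this gives
$$\beta_r(Y)+\beta_r(-Y)\leq0.$$
If $W$ is spin and negative definite with boundary $Y_0\sqcup Y_1$, the Borsuk-Ulam argument gives
$$\beta_{r_0}(Y_0)+\beta_{r_1}(Y_1)\geq\tfrac18b_2(W)$$
for large $r_0,r_1$ with $|r_0-r_1|\leq1$. These two inequalities imply the whole theorem, including the fact that $\beta_r(Y)$ stabilizes to a number independent of the metric.

Several ingredients come from earlier work. The use of $\pin$ symmetry for this problem, the choice of the middle family of classes $qv^k$, and the normalization by $n(Y,\s,g)$ are Manolescu's \cite{Spectrum, Man}. Inequalities like (3) originate with Fr{\o}yshov \cite{Froyshov}. Our formula for $a(\Phi)$ is modeled on the Seiberg-Witten curvature equation, and it exploits the sign behind Witten's a priori bound \cite{Witten}; for other modifications of those equations, see Furuta and Matsuo \cite{FM}. Reducing to an equivariant map in finite dimensions is the method of Furuta \cite{Furuta} and Bauer-Furuta \cite{BF}. The index is of the kind introduced by Fadell and Rabinowitz \cite{FR}, and Givental \cite{Givental} applied such an index to sublevel sets of homogeneous functions to define his nonlinear Maslov index. A different way to avoid Morse theory, through semi-infinite cycles and nonlinear moduli spaces, has been developed by Lipyanskiy \cite{Lip} and Suwara \cite{Suwara}. The new ingredients here are the function $f_r$ and the explicit connection $a(\Phi)$.

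We prove Theorem~\ref{thm:main} in full. We do not show that our $\beta$ coincides with the invariant of the same name in \cite{Man}, and the theorem does not require this.

\section{An index for free Pin(2)-spaces}
\label{sec:index}

In this section, homology and cohomology have coefficients in $\Z/2$. Vector spaces are finite-dimensional left modules over the quaternions $\HH$, with inner products invariant under the unit quaternions.

\subsection{The index}
Let $G=\pin=S^1\cup S^1j\subset\HH$. If $E$ has quaternionic dimension $n$, then $G$ acts freely on the unit sphere $S(E)$, and $P(E)=S(E)/G$ is a closed manifold of dimension $4n-2$. For an invariant open set $U\subseteq S(E)$, let $q\in H^1(U/G)$ be the class of the double cover $U/S^1\to U/G$. Let $v\in H^4(U/G)$ be the fourth Stiefel-Whitney class of the bundle $(U\times\HH)/G$. Both classes are natural under equivariant maps.

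The projection $P(E)\to\mathbb{HP}^{n-1}$ is a bundle with fiber $\mathbb{RP}^2$. The class $q$ restricts to the generator of $H^1(\mathbb{RP}^2)$, and $v$ is pulled back from the generator of $H^4(\mathbb{HP}^{n-1})$. Thus $v^n=0$, and by the Leray-Hirsch theorem
\begin{equation}
\label{eq:basis}
\{q^pv^k \mid 0\leq p\leq2,\ 0\leq k<n\}\ \text{ is a basis of } H^*(P(E)).
\end{equation}

\begin{definition}
The {\em index} of an invariant open set $U\subseteq S(E)$ is
$$\iota(U)=\min\{k\geq0\mid qv^k=0\text{ in }H^*(U/G)\}.$$
\end{definition}

In particular, $\iota(\emptyset)=0$ and $\iota(U)\leq\dim_{\HH}E$.

\subsection{Two inequalities}

\begin{lemma}
\label{lem:disjoint}
If $U,U'\subseteq S(E)$ are disjoint invariant open sets, then $\iota(U)+\iota(U')\leq\dim_{\HH}E$.
\end{lemma}

\begin{proof}
Let $n=\dim_{\HH}E$ and $k=\iota(U)$. We may assume $k\geq1$. Then $qv^{k-1}$ pairs nontrivially with some $z\in H_{4k-3}(U/G)$, so the image of $z$ in $H_{4k-3}(P(E))$ is nonzero. The Poincar\'e dual of this image has degree $4(n-k)+1$, so it equals $qv^{n-k}$ by \eqref{eq:basis}. By Poincar\'e duality for the open submanifold $U/G$, this class comes from the compactly supported cohomology of $U/G$. It therefore vanishes on $U'/G$, and $\iota(U')\leq n-k$.
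\end{proof}

The second inequality is a Borsuk-Ulam theorem, proved by the usual Lusternik-Schnirelmann argument.

\begin{lemma}
\label{lem:cover}
Let $U_0\subseteq S(E_0)$ and $U_1\subseteq S(E_1)$ be invariant open sets. Suppose that $S(V)$ is the union of three invariant open sets that admit continuous equivariant maps to $U_0$, $U_1$ and $S(F)$, respectively. Then
$$\iota(U_0)+\iota(U_1)\geq\dim_{\HH}V-\dim_{\HH}F.$$
\end{lemma}

\begin{proof}
Let $m=\dim_{\HH}F$. The classes $qv^{\iota(U_0)}$, $qv^{\iota(U_1)}$ and $v^m$ vanish, respectively, on three open sets that cover $P(V)$. Hence their product $q^2v^{\iota(U_0)+\iota(U_1)+m}$ vanishes on $P(V)$. Now apply \eqref{eq:basis}.
\end{proof}

\section{The invariant \texorpdfstring{$\beta$}{beta}}

We first recall the linear theory. We then define the numbers $\beta_r$, prove the two inequalities from the introduction, and deduce Theorem~\ref{thm:main}.

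Differential forms and inner products are real. The symbols $\langle\cdot,\cdot\rangle$ and $\|\cdot\|$ without subscripts refer to $L^2$, while $(\cdot,\cdot)$ and $|\cdot|$ are pointwise. We write $L^p_k$ for the Sobolev space with $k$ derivatives in $L^p$.

\subsection{Dirac operators}
\label{sec:dirac}
Let $W$ be a compact spin $4$-manifold with oriented boundary $Y$. Metrics on $W$ are always products near $Y$, and $t$ is the outward collar coordinate. Let $\Spin^\pm$ be the spinor bundles and $\rho$ the Clifford multiplication, with the conventions of \cite{KM}; self-dual forms act on $\Spin^+$. The restriction $\Spin^+|_Y$ is the spinor bundle of $Y$. On the collar, the Dirac operator $\Dirac\colon\Gamma(\Spin^+)\to\Gamma(\Spin^-)$ equals $\rho(dt)(\partial_t+\dirac)$, where $\dirac$ is the Dirac operator of $Y$. The manifold $-Y$ has the same spinor bundle as $Y$, with $\rho$ and $\dirac$ replaced by their negatives.

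The spinor bundles are quaternionic line bundles, and both $\rho$ and the spin connection $\nabla$ are $\HH$-linear. For one-forms $a$ on $W$ and $b$ on $Y$, put
$$\nabla_a=\nabla+ia,\qquad\Dirac_a=\Dirac+i\rho(a),\qquad\dirac_b=\dirac+i\rho(b).$$
Call a map from a $G$-space to a real vector space {\em odd} if it is $S^1$-invariant and changes sign under $j$. Since $ij=-ji$, we have $\Dirac_{-a}(j\Phi)=j\Dirac_a\Phi$. So if $\Phi\mapsto a(\Phi)$ is odd, then $\Phi\mapsto\Dirac_{a(\Phi)}\Phi$ is $G$-equivariant.

For $\Phi\in\Spin^+$, define $\tau(\Phi)\in\Lambda^+$ by requiring $(\omega,\tau(\Phi))=(i\rho(\omega)\Phi,\Phi)$ for all $\omega\in\Lambda^+$. The quadratic map $\tau$ is odd and parallel. It is $S^1$-invariant, so its derivative at $\Phi$ kills $i\Phi$. We may therefore compute $\nabla(\tau(\Phi))$ using any of the connections $\nabla_a$. Thus
\begin{equation}
\label{eq:kato}
|\tau(\Phi)|=\sqrt2\,|\Phi|^2,\qquad|\nabla(\tau(\Phi))|\leq c\,|\Phi|\,|\nabla_a\Phi|,
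\end{equation}
where $c$ is a universal constant, independent of $a$.

We will use the following three standard facts.

\medskip
\noindent{\bf (A) The Weitzenb\"ock formula} \cite[Section 4.5]{KM}. Let $s$ be the scalar curvature of $W$, let $\phi=\Phi|_Y$, and let $b=a|_Y$ be the pullback of $a$. Then
\begin{equation}
\label{eq:weitz}
\|\Dirac_a\Phi\|^2=\|\nabla_a\Phi\|^2+\frac14\int_Ws|\Phi|^2+\langle d^+a,\tau(\Phi)\rangle+\langle\dirac_b\phi,\phi\rangle.
\end{equation}
By continuity this holds for $a\in C^1$ and $\Phi\in L^2_1$. In that case $\phi\in L^2_{1/2}(Y)$, and the last term is the pairing of $L^2_{-1/2}$ with $L^2_{1/2}$.

\medskip
\noindent{\bf (B) The Atiyah-Patodi-Singer theorem} \cite[Theorems 3.10, 4.2 and 4.14]{APS}. Let $\D^+\subset L^2_1(W;\Spin^+)$ consist of the spinors whose boundary values lie in the closed span of the eigenspaces of $\dirac$ with positive eigenvalue. Then $\Dirac\colon\D^+\to L^2(W;\Spin^-)$ is Fredholm, and
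\begin{equation}
\label{eq:aps}
2\ind_{\HH}(\Dirac|_{\D^+})+\frac{\sigma(W)}8=\sum_\nu n(Y_\nu,\s_\nu,g_\nu).
\end{equation}
The sum is over the boundary components. Each term is a real number that depends only on the oriented component $Y_\nu$, its spin structure $\s_\nu$ and its metric $g_\nu$.

\medskip
\noindent{\bf (C) Hodge theory with cylindrical ends.} Suppose that $b_1(Y)=0$, and let $\widehat W=W\cup([0,\infty)\times Y)$. For $k\geq0$, the Hodge Laplacian on self-dual forms,
$$\Delta=2d^+d^*\colon L^2_{k+2}(\widehat W;\Lambda^+)\longrightarrow L^2_k(\widehat W;\Lambda^+),$$
is Fredholm, with kernel and cokernel of dimension $b_2^+(W)$. Indeed, on the end we have $\Lambda^+\cong T^*Y$ and $\Delta=-\partial_t^2+\Delta_Y$ with $\Delta_Y>0$, so $\Delta$ is Fredholm by \cite{LM}. Its kernel and cokernel both consist of the self-dual $L^2$ harmonic forms, which are determined by \cite[Proposition 4.9]{APS}.

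\medskip
We need two consequences of (B). Applying it to a spin manifold bounded by a connected $Y$ gives
\begin{equation}
\label{eq:rokhlin}
n(Y,\s,g)\in\tfrac18\Z,\qquad n(Y,\s,g)\equiv\mu(Y,\s)\pmod{2\Z}.
\end{equation}
Next, apply it to $[0,1]\times Y$ and expand spinors in eigenvectors of $\dirac$. A coefficient with nonzero eigenvalue must vanish at exactly one end, and contributes $0$ to the index. A coefficient with eigenvalue zero must vanish at both ends, and contributes $-1$. Hence
\begin{equation}
\label{eq:nrev}
n(Y,\s,g)+n(-Y,\s,g)=-2\dim_{\HH}\ker\dirac.
\end{equation}

\subsection{Numerical invariants}
Let $Y$ be a closed spin Riemannian $3$-manifold with $b_1(Y)=0$. On coclosed one-forms, the operator $L=*d$ is self-adjoint, with discrete spectrum and no kernel. Let $\B$ be the Hilbert space of coclosed $L^2_3$ one-forms, with norm $\|b\|_{\B}=\|L^3b\|$. It is the orthogonal sum of the positive and negative spectral subspaces $\B^+$ and $\B^-$ of $L$. By Sobolev embedding, there is a constant $\kappa$ such that $\sup|b|\leq\kappa\|b\|_{\B}$.

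For an $L^2$ spinor $\phi$ on $Y$, define $u^\pm(\phi)\in\B^\pm$ by
$$\langle b,u^\pm(\phi)\rangle_{\B}=\langle i\rho(b)\phi,\phi\rangle\quad\text{for all }b\in\B^\pm.$$
The maps $u^\pm$ are odd and quadratic. Since $i\rho(b)$ is symmetric with pointwise norm $|b|$,
\begin{equation}
\label{eq:lip}
\|u^\pm(\phi)-u^\pm(\psi)\|_{\B}\leq\kappa\,\|\phi-\psi\|\,\|\phi+\psi\|.
\end{equation}
For an integer $r\geq1$ and $\phi\in L^2_{1/2}$, set
$$f_r(\phi)=\langle\dirac\phi,\phi\rangle+r\|u^-(\phi)\|_{\B}-r\|u^+(\phi)\|_{\B}.$$
This is the max-min function of the introduction. It is continuous, $G$-invariant and homogeneous of degree two.

Let $E_r$ be the sum of the eigenspaces of $\dirac$ with eigenvalues in $[-r^3,r^3]$, with the $L^2$ inner product. Let $m_r$ be the quaternionic dimension of the part with eigenvalues in $[-r^3,0]$.

\begin{definition}
For a rational homology $3$-sphere $Y$ with spin structure $\s$ and metric $g$, let $U_r(Y)=\{\psi\in S(E_r)\mid f_r(\psi)<0\}$ and
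\begin{equation}
\label{eq:beta}
\beta_r(Y,\s,g)=2\iota(U_r(Y))-2m_r(Y)-n(Y,\s,g).
\end{equation}
\end{definition}

\begin{proposition}
\label{prop:minus}
For every $r$, we have $\beta_r(Y,\s,g)+\beta_r(-Y,\s,g)\leq0$.
\end{proposition}

\begin{proof}
Reversing the orientation negates $\dirac$, $\rho$ and $L$. It therefore preserves $E_r$, replaces $u^\pm$ by $-u^\mp$, and replaces $f_r$ by $-f_r$. So $U_r(Y)$ and $U_r(-Y)$ are disjoint subsets of $S(E_r)$, and Lemma~\ref{lem:disjoint} gives
$$\iota(U_r(Y))+\iota(U_r(-Y))\leq\dim_{\HH}E_r=m_r(Y)+m_r(-Y)-\dim_{\HH}\ker\dirac.$$
Combine this with \eqref{eq:nrev}.
\end{proof}

The cut-off $r^3$ was chosen so that the higher eigenspaces cannot lower $f_r$ by much.

\begin{lemma}
\label{lem:cutoff}
Suppose that $r\geq4\kappa^2$, and that $\phi\in L^2_{1/2}$ is orthogonal to the eigenspaces of $\dirac$ with eigenvalue less than $-r^3$. If $\psi$ is the orthogonal projection of $\phi$ to $E_r$, then
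$$f_r(\phi)\geq f_r(\psi)-\|\phi\|^2.$$
\end{lemma}

\begin{proof}
Let $x=\|\phi-\psi\|$. The spinor $\phi-\psi$ involves only eigenvalues greater than $r^3$, and $\|\phi+\psi\|\leq2\|\phi\|$. By \eqref{eq:lip},
\[
f_r(\phi)-f_r(\psi)\geq r^3x^2-4\kappa r\|\phi\|\,x\geq-\frac{4\kappa^2}r\|\phi\|^2.\qedhere
\]
\end{proof}

\subsection{Connections on four-manifolds}
Let $W$ and $Y=\partial W$ be as in Section~\ref{sec:dirac}. By a {\em test form} we mean a smooth self-dual two-form with compact support in the interior of $W$. The next lemma says that finitely many curvature forms suffice to make the interior terms of \eqref{eq:weitz} positive. It is essential that they do not depend on $a$.

\begin{lemma}
\label{lem:test}
Given a metric on $W$, there are test forms $\omega_1,\dots,\omega_p$ such that
$$\|\nabla_a\Phi\|^2+\frac14\int_Ws|\Phi|^2+\sum_{k=1}^p\langle\omega_k,\tau(\Phi)\rangle^2\geq3+\|\phi\|^2$$
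for every $C^1$ one-form $a$ and every $\Phi\in L^2_1(W;\Spin^+)$ with $\|\Phi\|=1$. Here $\phi=\Phi|_Y$.
\end{lemma}

\begin{proof}
Put $x=\|\nabla_a\Phi\|$. All constants below are independent of $a$ and $\Phi$. By \eqref{eq:kato} and the Cauchy-Schwarz inequality,
\begin{equation}
\label{eq:l11}
\|\tau(\Phi)\|_{L^1}=\sqrt2,\qquad\|\nabla(\tau(\Phi))\|_{L^1}\leq cx.
\end{equation}
Restriction $L^1_1(W)\to L^1(Y)$ is bounded. Applying it to $\tau(\Phi)$ bounds $\|\phi\|^2$ by a constant times $1+x$. So for some $C$,
$$\|\nabla_a\Phi\|^2+\frac14\int_Ws|\Phi|^2-3-\|\phi\|^2\geq x^2-C(1+x).$$
Choose $x_0$ and $N$ such that the right side is nonnegative for $x\geq x_0$, and is at least $-N$ for all $x$. It remains to arrange that $\sum_k\langle\omega_k,\tau(\Phi)\rangle^2\geq N$ whenever $x\leq x_0$.

The inclusion $L^1_1(W)\subset L^1(W)$ is compact. By \eqref{eq:l11}, the forms $\tau(\Phi)$ coming from pairs $(a,\Phi)$ with $x\leq x_0$ therefore lie in a single compact subset $K$ of the sphere of radius $\sqrt2$ in $L^1(W;\Lambda^+)$. Each $\eta\in K$ is nonzero, so some test form $\omega$ satisfies $\langle\omega,\eta\rangle^2>N$. This condition is open in $\eta$, so finitely many test forms serve for all of $K$.
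\end{proof}

We now realize these forms as curvatures, with control over the boundary values.

\begin{lemma}
\label{lem:extend}
Suppose that $b_1(Y)=0$ and $b_2^+(W)=0$. Every metric on $Y$ extends to a metric on $W$ with the following properties:
\begin{enumerate}[(a)]
\item Every test form equals $d^+a$ for some $C^1$ one-form $a$ with $a|_Y\in\B^+$.
\item There is a bounded linear map $e\colon\B^-\to C^1(W;T^*W)$ such that, for all $b\in\B^-$,
$$d^+e(b)=0,\qquad e(b)|_Y-b\in\B^+,\qquad\bigl\|e(b)|_Y-b\bigr\|_{\B}\leq\tfrac16\|b\|_{\B}.$$
\end{enumerate}
\end{lemma}

\begin{proof}
Start with any extension and form $\widehat W$. The required metric will be that of $W_T=W\cup([0,T]\times Y)\cong W$, for some large $T\geq1$. Fix a smooth function $\chi(t)$ that vanishes for $t\leq\frac12$ and equals $1$ for $t\geq1$.

By (C), the operator $\Delta$ is invertible. So $Q=2d^*\Delta^{-1}\colon L^2_3\to L^2_4$ is a bounded right inverse of $d^+$ on $\widehat W$. On the end, a one-form $y(t)+h(t)\,dt$ lies in the kernel of $d^+$ exactly when
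\begin{equation}
\label{eq:asd}
\partial_ty+*dy=dh,
\end{equation}
where $*$ and $d$ are taken on $Y$. Suppose that $\omega\in L^2_3$ vanishes for $t\geq t_0$, with $0\leq t_0\leq T$. Let $z(t)$ be the coclosed part of the pullback of $Q\omega$ to $\{t\}\times Y$. By \eqref{eq:asd}, we have $\partial_tz=-Lz$ for $t\geq t_0$. Since $z$ is square integrable, only positive eigenvalues of $L$ can occur in it for $t\geq t_0$. With the trace theorem, this gives
\begin{equation}
\label{eq:decay}
z(T)\in\B^+,\qquad\|z(T)\|_{\B}\leq\|z(t_0)\|_{\B}\leq C\|\omega\|_{L^2_3},
\end{equation}
where $C$ is independent of $T$.

The full pullback of $Q\omega$ to $\{T\}\times Y$ is $z(T)+d\xi$, for a unique $\xi\in L^2_4(Y)$ with mean zero on each component. Define $Q_T\omega=Q\omega-d(\chi\xi)$ on $W_T$. Then $d^+Q_T\omega=\omega$, and the boundary value of $Q_T\omega$ is $z(T)$. Since $L^2_4(W_T)\subset C^1$ and $L^2_4(Y)\subset C^2$, the linear map $Q_T$ is bounded into $C^1$. Taking $t_0=T$ proves (a), for every $T$.

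For $b\in\B^-$, let $\tilde b=\chi(t)\exp((T-t)L)\,b$ on $[0,T]\times Y$, extended by zero over $W$. As a function of $t$, it is continuous into $L^2_3(Y)\subset C^1$ and continuously differentiable into $L^2_2(Y)\subset C^0$. So $b\mapsto\tilde b$ is bounded into $C^1(W_T)$. By \eqref{eq:asd},
$$\omega_b:=d^+\tilde b=\bigl(\chi'(t)\,dt\wedge\exp((T-t)L)\,b\bigr)^+.$$
This form is supported in $[0,1]\times Y$, and we extend it by zero to $\widehat W$. If $\delta>0$ is the least absolute value of an eigenvalue of $L$, then
$$\|\omega_b\|_{L^2_3}\leq C'\exp(-\delta(T-1))\,\|b\|_{\B},$$
with $C'$ independent of $T$. Set $e(b)=\tilde b-Q_T\omega_b$. Applying \eqref{eq:decay} with $t_0=1$ proves (b) for large $T$.
\end{proof}

\subsection{Behavior under cobordisms}
It is convenient to give both ends of a cobordism the boundary orientation.

\begin{proposition}
\label{prop:cob}
Let $(W,\tf)$ be a compact, negative-definite, spin $4$-manifold whose oriented boundary is the disjoint union of rational homology spheres $Y_0$ and $Y_1$. Fix metrics $g_0$ and $g_1$ on them. For all sufficiently large integers $r_0,r_1$ with $|r_0-r_1|\leq1$,
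$$\beta_{r_0}(Y_0,\tf|_{Y_0},g_0)+\beta_{r_1}(Y_1,\tf|_{Y_1},g_1)\geq\tfrac18b_2(W).$$
\end{proposition}

\begin{proof}
Let $Y=Y_0\sqcup Y_1$, so that $\B^\pm$ is the orthogonal sum of the corresponding spaces for $Y_0$ and $Y_1$. Choose a metric on $W$ and a map $e$ as in Lemma~\ref{lem:extend}. For this metric, choose $\omega_1,\dots,\omega_p$ as in Lemma~\ref{lem:test}. Then choose $C^1$ forms $a_k$ with $d^+a_k=\omega_k$ and $a_k|_Y\in\B^+$, and put
$$C_0=\sqrt2\,\sum_k\sup|\omega_k|\cdot\bigl\|a_k|_Y\bigr\|_{\B}.$$
None of these choices involves $r_0$ or $r_1$. Assume that $r=\min(r_0,r_1)$ is at least $2C_0$, and large enough for Lemma~\ref{lem:cutoff} to apply on both components. From now on $r_0$ and $r_1$ are fixed.

Let $\D\subset L^2_1(W;\Spin^+)$ consist of the spinors $\Phi$ such that, for $\nu=0,1$, the restriction $\phi_\nu=\Phi|_{Y_\nu}$ is orthogonal to the eigenspaces with eigenvalue less than $-r_\nu^3$. Write $\psi_\nu$ for the projection of $\phi_\nu$ to $E_{r_\nu}(Y_\nu)$. The space $\D$ contains $\D^+$ with quaternionic codimension $m_{r_0}(Y_0)+m_{r_1}(Y_1)$, and $\sigma(W)=-b_2(W)$. By (B), the operator $\Dirac\colon\D\to L^2$ is Fredholm, with
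\begin{equation}
\label{eq:index}
2\ind_{\HH}(\Dirac|_{\D})=\tfrac18b_2(W)+\sum_{\nu=0,1}\bigl(2m_{r_\nu}(Y_\nu)+n(Y_\nu,\tf|_{Y_\nu},g_\nu)\bigr).
\end{equation}

\medskip
\noindent{\em Step 1: The connection.} For $\Phi\in\D$ with $\|\Phi\|=1$, define
$$a(\Phi)=\sum_k\langle\omega_k,\tau(\Phi)\rangle\,a_k+e(b_0^-,b_1^-),\qquad\text{where}\quad b_\nu^-=\frac{r_\nu^2\,u^-(\phi_\nu)}{1+r_\nu\|u^-(\phi_\nu)\|_{\B}}.$$
The map $\Phi\mapsto a(\Phi)$ is odd, and continuous from $L^2_1$ to $C^1$. We have $|\langle\omega_k,\tau(\Phi)\rangle|\leq\sqrt2\sup|\omega_k|$ and $\|b_\nu^-\|_{\B}\leq r_\nu$. Hence $\|a(\Phi)\|_{C^1}\leq M$, for some $M$ independent of $\Phi$. We claim that
\begin{equation}
\label{eq:key}
f_{r_0}(\psi_0)\geq0\ \text{ and }\ f_{r_1}(\psi_1)\geq0\quad\Longrightarrow\quad\|\Dirac_{a(\Phi)}\Phi\|\geq1.
\end{equation}

By Lemma~\ref{lem:extend}, the restriction of $a(\Phi)$ to $Y_\nu$ is $b_\nu=b_\nu^-+b_\nu^+$, where $b_\nu^+\in\B^+$ and
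$$\|b_\nu^+\|_{\B}\leq C_0+\tfrac16(r_0+r_1)\leq C_0+\tfrac12r\leq r_\nu.$$
The inequality $x^2/(1+x)\geq x-1$, with $x=r_\nu\|u^-(\phi_\nu)\|_{\B}$, gives
$$\langle b_\nu^-,u^-(\phi_\nu)\rangle_{\B}\geq r_\nu\|u^-(\phi_\nu)\|_{\B}-1.$$
Using these two bounds and then Lemma~\ref{lem:cutoff}, we get
\begin{align*}
\langle\dirac_{b_\nu}\phi_\nu,\phi_\nu\rangle
&=\langle\dirac\phi_\nu,\phi_\nu\rangle+\langle b_\nu^-,u^-(\phi_\nu)\rangle_{\B}+\langle b_\nu^+,u^+(\phi_\nu)\rangle_{\B}\\
&\geq f_{r_\nu}(\phi_\nu)-1\ \geq\ f_{r_\nu}(\psi_\nu)-\|\phi_\nu\|^2-1.
\end{align*}
So under the hypothesis of \eqref{eq:key}, the boundary term in \eqref{eq:weitz} is at least $-2-\|\phi\|^2$. On the other hand,
$$\langle d^+a(\Phi),\tau(\Phi)\rangle=\sum_k\langle\omega_k,\tau(\Phi)\rangle^2,$$
so by Lemma~\ref{lem:test} the other three terms add up to at least $3+\|\phi\|^2$. This proves \eqref{eq:key}.

\medskip
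\noindent{\em Step 2: Reduction to finite dimensions.} Since $\Dirac|_{\D}$ is Fredholm, there is an estimate $\|\Phi\|_{L^2_1}\leq C(\|\Dirac\Phi\|+\|\Phi\|)$ on $\D$. Therefore the set
$$Z=\bigl\{\,i\rho(a(\Phi))\Phi\ \big|\ \Phi\in\D,\ \|\Phi\|=1,\ \|\Dirac\Phi\|\leq M\,\bigr\}$$
is bounded in $L^2_1$, and so precompact in $L^2$. Choose a finite-dimensional quaternionic subspace $F\subset L^2(W;\Spin^-)$ such that $F+\Dirac(\D)=L^2$, and such that each point of $Z$ is at distance less than $1$ from $F$. Let $V=\{\Phi\in\D\mid\Dirac\Phi\in F\}$, with the $L^2$ inner product. Then
\begin{equation}
\label{eq:dim}
\dim_{\HH}V-\dim_{\HH}F=\ind_{\HH}(\Dirac|_{\D}).
\end{equation}
Let $\pr_F$ be the orthogonal projection to $F$. The map
$$\Psi\colon S(V)\to F,\qquad\Psi(\Phi)=\pr_F\bigl(\Dirac_{a(\Phi)}\Phi\bigr)=\Dirac\Phi+\pr_F\bigl(i\rho(a(\Phi))\Phi\bigr)$$
is continuous and $G$-equivariant. If $\Psi(\Phi)=0$, then $\|\Dirac\Phi\|\leq M$. In that case $i\rho(a(\Phi))\Phi\in Z$, and
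\begin{equation}
\label{eq:small}
\|\Dirac_{a(\Phi)}\Phi\|=\bigl\|(1-\pr_F)\bigl(i\rho(a(\Phi))\Phi\bigr)\bigr\|<1.
\end{equation}

\medskip
\noindent{\em Step 3: The covering.} By \eqref{eq:key} and \eqref{eq:small}, the three invariant open sets
$$\{f_{r_0}(\psi_0)<0\},\qquad\{f_{r_1}(\psi_1)<0\},\qquad\{\Psi\neq0\}$$
cover $S(V)$. They map equivariantly to $U_{r_0}(Y_0)$, $U_{r_1}(Y_1)$ and $S(F)$, by $\psi_0/\|\psi_0\|$, $\psi_1/\|\psi_1\|$ and $\Psi/\|\Psi\|$, respectively. Lemma~\ref{lem:cover} and \eqref{eq:dim} give
$$\iota(U_{r_0}(Y_0))+\iota(U_{r_1}(Y_1))\geq\ind_{\HH}(\Dirac|_{\D}).$$
By \eqref{eq:beta} and \eqref{eq:index}, this is the desired inequality.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
Let $g$ and $g'$ be metrics on a spin rational homology sphere $(Y,\s)$. The cylinder $[0,1]\times Y$ has $b_2=0$ and boundary $-Y\sqcup Y$. Propositions~\ref{prop:cob} and~\ref{prop:minus} give
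\begin{equation}
\label{eq:squeeze}
\beta_{r'}(Y,\s,g')\ \geq\ -\beta_r(-Y,\s,g)\ \geq\ \beta_r(Y,\s,g)
\end{equation}
for all large $r,r'$ with $|r-r'|\leq1$. Exchanging $(r,g)$ with $(r',g')$ shows that the outer terms are equal. So equality holds throughout \eqref{eq:squeeze}.

Taking $g'=g$ and $r'=r+1$, we see that the sequence $\beta_r(Y,\s,g)$ is eventually constant. Taking $r'=r$, we see that its limit does not depend on $g$. The construction is natural under spin isometries, so
$$\beta(Y,\s):=\lim_{r\to\infty}\beta_r(Y,\s,g)$$
is an invariant of $(Y,\s)$. Equality in \eqref{eq:squeeze} gives property (1). Formulas \eqref{eq:beta} and \eqref{eq:rokhlin} show that $\beta(Y,\s)\in\frac18\Z$, and they give property (2). Finally, a cobordism as in (3) has boundary $-Y_0\sqcup Y_1$, so Proposition~\ref{prop:cob} gives
$$\beta(-Y_0,\tf|_{Y_0})+\beta(Y_1,\tf|_{Y_1})\geq\tfrac18b_2(W).$$
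Together with (1), this is property (3).
\end{proof}

\begin{remark}
For $p=0,1,2$, let $\iota_p(U)$ be the least $k$ such that $q^pv^k$ vanishes on $U/G$. Lemmas~\ref{lem:disjoint} and~\ref{lem:cover} hold, with the same proofs, if we use $\iota_p$ for one set and $\iota_{2-p}$ for the other. Thus $\iota_0$ and $\iota_2$ give invariants $\alpha$ and $\gamma$ that satisfy (2) and (3), with $\alpha(-Y,\s)=-\gamma(Y,\s)$. They play the role of the other two invariants in \cite{Man}.
\end{remark}

\section{Further directions}

We expect the invariants defined here to agree with Manolescu's. More precisely, one can ask whether the unreduced suspension of $U_r(Y)$, for large $r$ and after a suitable desuspension, represents the equivariant Floer homotopy type of \cite{Spectrum, Man}. A positive answer would describe that homotopy type without reference to a flow. It would also be useful for examples. Formula \eqref{eq:beta} is convenient for proving Theorem~\ref{thm:main}, but the computations for Brieskorn spheres in \cite{Man} rely on knowing the solutions of the Seiberg-Witten equations.

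\end{document}
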